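# Counting colorings of large-girth graphs with Δ+1 colors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bandyopadhyay and Gamarnik approximated the logarithm of the number of proper $q$-colorings of graphs with maximum degree $\Delta$ and diverging girth, for $q\ge\Delta+1$. We give a deterministic FPTAS for the number itself, in the same range of $q$ and at constant girth. The best previous result required $q\ge\Delta+3$. The main step is a proof of the conjecture that colorings of trees have strong spatial mixing for every $q\ge\Delta+1$. We also obtain $O(n\log n)$ mixing of Glauber dynamics at constant girth for $q\ge\Delta+2$. Finally, we show that the Bandyopadhyay–Gamarnik formula holds if and only if $q\ge\Delta$.

## 1. Introduction

Throughout, $\Delta\ge3$ and logarithms are natural. Graphs are finite and simple, with $n$ vertices, $m$ edges and maximum degree at most $\Delta$. Let $Z(G)$ be the number of proper $q$-colorings of $G$.

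### Previous results

Bandyopadhyay and Gamarnik [BG, Theorems 2 and 4] proved that for $q\ge\Delta+1$,

$$
\lim_{g\to\infty}\ \sup_{\operatorname{girth}(G)\ge g}\left|\frac{\log Z(G)}n-\log q-\frac mn\log\Big(1-\frac1q\Big)\right|=0. \tag{1}
$$

This determines $Z(G)$ up to a factor $e^{o(n)}$ when the girth diverges. Their companion algorithm for independent sets was superseded by Weitz's FPTAS [W], which has a matching hardness result [SS]. For colorings, the best known results were as follows.

* **Spatial mixing on trees.** Jonasson [J] proved weak spatial mixing for $q\ge\Delta+1$. Strong spatial mixing, in which vertices near the root may also be precolored, was conjectured in the same range. It was known for $(q,\Delta)=(4,3)$ [GS]. Improving on [EGHSV], Chen, Liu, Mani and Moitra [CLMM] proved it for $q\ge\Delta+3$.
* **Deterministic counting.** Chen, Feng, Guo, Zhang and Zou [CFGZZ] gave an FPTAS for $q\ge\Delta+3$ and girth at least a constant depending on $\Delta$.
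* **Glauber dynamics.** Mixing in $O(n\log n)$ steps was known under the same two conditions [CLMM].

A complementary line of recent work [JMV, CL, Y] weakens the girth assumption while using more colors. Our results do not subsume that work.

### New results

An *instance* $I=(G,L)$ is a graph together with lists $L(v)\subseteq[q]$ satisfying

$$|L(v)|\ge\deg(v)+1\qquad\text{for all }v.$$

Ordinary $q$-coloring with $q\ge\Delta+1$ is a special case. Let $Z(I)$ be the number of proper list colorings; it is positive by greedy coloring. Let $\mu$ be the uniform measure on these colorings, $\sigma$ a sample from $\mu$, and $\mu_u$ the law of $\sigma_u$. Put

$$\rho=e^{-1/(40\Delta)}.$$

**Theorem 1 (strong spatial mixing).** Let $(T,L)$ be an instance on a tree and $u$ a vertex. Let $\tau,\tau'$ be proper list colorings of a set $\Lambda\not\ni u$ that agree at all vertices at distance less than $k$ from $u$. Then the conditional marginals satisfy

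$$d_{\rm TV}(\mu_u^\tau,\mu_u^{\tau'})\le3\sqrt\Delta\,\rho^k.$$

**Theorem 2 (FPTAS).** There is $g_0(\Delta)=O(\Delta^2\log^2\Delta)$ with the following property. For each fixed $q$, a deterministic algorithm, given an instance $I$ of girth at least $g_0$ and $\varepsilon\in(0,1)$, computes $Z(I)$ within a factor $1\pm\varepsilon$ in time $(n/\varepsilon)^{O_{q,\Delta}(1)}$. In particular, this applies to $Z(G)$ for every $q\ge\Delta+1$.

**Theorem 3 (Glauber dynamics).** If $q\ge\Delta+2$ and $G$ has girth at least $g_0(\Delta)$, then Glauber dynamics on the $q$-colorings of $G$ has $\varepsilon$-mixing time $O_{q,\Delta}(n\log(n/\varepsilon))$.

**Theorem 4 (exact range of the formula).** Let $q\ge2$. Then (1) holds if and only if $q\ge\Delta$. For $q<\Delta$ it fails even on $\Delta$-regular bipartite graphs.

For example, cubic graphs of diverging girth have $(\sqrt{8/3}+o(1))^n$ proper 3-colorings, although 3-colorings of the cubic tree do not have a unique Gibbs measure.

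The numbers of colors in Theorems 1 and 3 are optimal.

* For $q\le\Delta$, color a $(q-1)$-ary tree so that the children of each vertex show all the other colors. The leaves then determine the root [BW].
* For $q=\Delta+1$, there are covers of $K_{\Delta+1}$ of arbitrarily large girth. Glauber dynamics cannot leave a coloring lifted from $K_{\Delta+1}$.

The new case of Theorem 4 is $q=\Delta$. The failure for $q<\Delta$ reflects a known instability on random bipartite graphs [GSV], and we include a direct proof. We do not obtain an FPTAS for $q=\Delta$.

### Methods

We follow [CLMM] in bounding the derivative of the tree recursion in a weighted $\ell^2$ norm. The new ingredient is the norm itself, which contracts with no spare colors (Lemma 5). The use of two radii and of a randomly chosen vertex of a sphere also comes from [CLMM]. A recursion that halves the error at each level was used in [CFGZZ]; we replace their linear programs by an explicit formula.

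The proofs of Theorems 1 and 2 are self-contained. Theorem 3 uses a theorem of Chen, Liu and Vigoda [CLV]. The case $q=\Delta$ of Theorem 4 uses a recent theorem of Wu, Xu and Yang [WXY]. Both are stated where they are needed.

## 2. A contracting norm

Let $\mathcal P$ be the convex set of probability vectors on $[q]$ whose entries are all at most $1/2$. A *tangent vector* at a probability vector $p$ is a vector $\dot p(c)=p(c)f(c)$ with $\mathbb E_pf=0$. Write $\chi_p(\dot p)^2=\mathbb E_pf^2$. By Cauchy–Schwarz, $\|\dot p\|_1\le\chi_p(\dot p)$.

For $0\le x\le1/2$, put

$$\ell(x)=-\log(1-x),\qquad \omega(x)=\frac{1-x/2}{(1-x)^2}.$$

On this interval,

$$
1\le\omega(x)\le\frac{1+x}{1-x}\le3,\qquad x\le\frac{x}{1-x/2}\le\ell(x)\le2x\log2. \tag{2}
$$

The middle inequality for $\omega$ is equivalent to $x^2\le x/2$. The lower bound on $\ell$ follows by comparing power series, and the upper bound by convexity.

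For $p\in\mathcal P$, define

$$
a(p)=2-\sum_c\ell(p(c)),\qquad N_p(\dot p)=\sum_c\omega(p(c))\,p(c)f(c)^2,\qquad \|\dot p\|_p^2=\frac{N_p(\dot p)}{a(p)}.
$$

By (2) we have $0.6<a(p)\le1$. Hence

$$
\chi_p(\dot p)^2\le N_p(\dot p)\le\|\dot p\|_p^2\le5\chi_p(\dot p)^2. \tag{3}
$$

Given $p_1,\dots,p_d\in\mathcal P$ and a list $L$ with $|L|\ge d+1$, the *tree recursion* outputs

$$
p(c)=\frac{\mathbf 1_{c\in L}}{z}\prod_{i=1}^d(1-p_i(c)),\qquad z=\sum_{c\in L}\prod_{i=1}^d(1-p_i(c)). \tag{4}
$$

Since $\prod_i(1-p_i(c))\ge1-\sum_ip_i(c)$, we have $z\ge|L|-d$.

**Lemma 5.** Let $\dot p_i$ be a tangent vector at $p_i$ with $\|\dot p_i\|_{p_i}\le X$ for each $i$. Let $\dot p$ be the derivative of (4) in the direction $(\dot p_1,\dots,\dot p_d)$.

(a) If $|L|\ge d+1$, then $\chi_p(\dot p)^2\le(d/e)X^2$.

(b) If $|L|\ge d+2$, then $p\in\mathcal P$ and
$$\|\dot p\|_p^2\le\frac{d}{d+1/20}\,X^2.$$

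*Proof.* Write $\dot p_i=p_if_i$ and $N_i=N_{p_i}(\dot p_i)$. Set

$$s(c)=\sum_i\ell(p_i(c)),\qquad h(c)=-\sum_i\frac{p_i(c)f_i(c)}{1-p_i(c)}.$$

Then $p(c)=e^{-s(c)}/z$ for $c\in L$. Differentiating (4) gives $\dot p=pf$ with $f=h-\mathbb E_ph$.

By (2), $x^2/(1-x)^2\le\ell(x)\cdot x\omega(x)$. Cauchy–Schwarz therefore gives

$$
h(c)^2\le s(c)\sum_i\omega(p_i(c))\,p_i(c)f_i(c)^2. \tag{5}
$$

Since $z\ge1$, we have $p(c)s(c)\le s(c)e^{-s(c)}\le1/e$. Thus $\mathbb E_pf^2\le\mathbb E_ph^2\le e^{-1}\sum_iN_i$, which proves (a).

Now suppose $|L|\ge d+2$, so that $z\ge2$. Put

$$\beta=1/z\le1/2,\qquad y=ez-2>3,\qquad W(c)=\omega(p(c)),\qquad A=\sum_ia(p_i).$$

Every entry of $p$ is at most $\beta$, so $p\in\mathcal P$.

**Step 1: $\mathbb E_p[Wh^2]\le y^{-1}\sum_iN_i$.**

Fix $c\in L$ and let $x=p(c)$. Then

$$\frac1{x\omega(x)}=\frac1x+\frac1{2-x}-2\ge\frac1x-\frac32.$$

We use $\log t\le t-1$ and $\log(1+2/y)\ge2/(y+1)\ge3/(2y)$. These give

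$$
s(c)=\log\frac1{xy}+\log\frac yz\le\frac1{xy}-\log\Big(1+\frac2y\Big)\le\frac1y\Big(\frac1x-\frac32\Big).
$$

Hence $p(c)W(c)s(c)\le1/y$. Multiply (5) by $p(c)W(c)$ and sum over $c$.

**Step 2: $(1-\beta^2)N_p(\dot p)\le\mathbb E_p[Wh^2]$.**

This is a form of Kantorovich's inequality. By (2), $1\le W\le(1+\beta)/(1-\beta)$, which is equivalent to $|W-(1+\beta)|\le\beta W$. Since $\mathbb E_pf=0$,

$$
|\mathbb E_p[Wf]|=|\mathbb E_p[(W-1-\beta)f]|\le\beta\,\mathbb E_p[W|f|]\le\beta\sqrt{\mathbb E_p[W]\,\mathbb E_p[Wf^2]}.
$$

The function $h-f$ is constant. Minimizing over the value of this constant gives

$$
\mathbb E_p[Wh^2]\ge\mathbb E_p[Wf^2]-\frac{(\mathbb E_p[Wf])^2}{\mathbb E_p[W]}\ge(1-\beta^2)N_p(\dot p).
$$

**Step 3: $ez\ge A+4$.**

Since $e^{1-s}\ge2-s$,

$$
ez=\sum_{c\in L}e^{1-s(c)}\ge2|L|-\sum_i\sum_{c\in[q]}\ell(p_i(c))=2|L|-2d+A\ge A+4.
$$

**Step 4: $y(1-\beta^2)a(p)\ge ez-3.95$.**

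The function $\ell(x)/x$ is increasing, so

$$
a(p)\ge2-\frac{\ell(\beta)}\beta=1-\frac\beta2-\beta^2\sum_{k\ge0}\frac{\beta^k}{k+3}\ge1-\frac\beta2-0.55\beta^2.
$$

Here we bounded the series by its value at $\beta=1/2$, which is $8\log2-5<0.55$. It follows that

$$(1-\beta^2)a(p)\ge1-\beta r(\beta),\qquad r(\beta)=0.5+1.55\beta-0.5\beta^2-0.55\beta^3.$$

The polynomial $r$ is concave on $[0,\infty)$. Its tangent line at $0.35$ is $0.6084125+0.997875\beta$, so $r(\beta)\le\beta+0.61$. Using $y\beta=e-2\beta$ and the arithmetic–geometric mean inequality, we obtain

$$
y(1-\beta^2)a(p)\ge y-(e-2\beta)(\beta+0.61)\ge y-\frac{(e+1.22)^2}{8}\ge y-1.95=ez-3.95.
$$

**Conclusion.** We have $\sum_iN_i\le AX^2$ and $A\le d$. The four steps give

$$
\|\dot p\|_p^2\le\frac{\sum_iN_i}{y(1-\beta^2)a(p)}\le\frac{A}{A+1/20}X^2\le\frac d{d+1/20}X^2.\qquad\blacksquare
$$

## 3. Decay of correlations on trees

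To *pin* a vertex $v$ to a color $c\in L(v)$, delete $v$ and remove $c$ from the lists of its neighbors. The result $I^{v=c}$ is again an instance, and its girth is no smaller. In particular $\mu_v(c)>0$, and the measure of $I^{v=c}$ is $\mu$ conditioned on $\sigma_v=c$. Write $S_j(u)$ for the set of vertices at distance exactly $j$ from $u$.

Consider an instance on a tree rooted at $u$. Let $p_v$ be the marginal at $v$ of a uniform coloring of the subtree formed by $v$ and its descendants. These vectors satisfy (4), and $p_u=\mu_u$.

A non-root vertex with $d$ children has $d\le\Delta-1$ and at least $d+2$ colors. By induction from the leaves, its vector lies in $\mathcal P$. The factor in Lemma 5(b) at such a vertex is at most $1-1/(20\Delta)\le\rho^2$.

Fix $j\ge1$. Iterating (4) expresses $\mu_u$ as a rational function $\Phi$ of $(p_v)_{v\in S_j(u)}$. This function depends only on the tree and the lists at depths less than $j$.

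Take any inputs in $\mathcal P$, and tangent vectors at them with $\chi\le X$. Apply (3) at depth $j$, Lemma 5(b) at depths $j-1,\dots,1$, and Lemma 5(a) at the root. The resulting derivative satisfies

$$
\tfrac12\|\dot\Phi\|_1\le\tfrac12\sqrt{5\Delta/e}\;\rho^{j-1}X\le0.7\sqrt\Delta\,\rho^jX, \tag{6}
$$

where we used $\rho^{-1}\le e^{1/120}$.

**Lemma 6.** Let $(T,L)$ and $(T,L')$ be instances on the same tree, rooted at $u$. If their lists agree at all depths less than $j$, then
$$d_{\rm TV}(\mu_u,\mu'_u)\le2.2\sqrt\Delta\,\rho^j.$$

*Proof.* We may assume $j\ge1$, since otherwise the bound exceeds 1. For $v\in S_j(u)$ and $0<t<1$, let $p_v^t=(1-t)p_v+tp'_v\in\mathcal P$. Its derivative $p'_v-p_v$ is a tangent vector at $p_v^t$.

The ratio $|p'_v(c)-p_v(c)|/p_v^t(c)$ is at most $1/t$ when $p'_v(c)>p_v(c)$, and at most $1/(1-t)$ when $p'_v(c)<p_v(c)$. The positive and negative parts of $p'_v-p_v$ each have mass at most 1. Therefore

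$$\chi_{p_v^t}(p'_v-p_v)^2\le\frac1t+\frac1{1-t}=\frac1{t(1-t)}.$$

Integrate (6) over $t$, using $\int_0^1(t(1-t))^{-1/2}\,dt=\pi$ and $0.7\pi<2.2$. ∎

**Proof of Theorem 1.** Pin $\tau$ and $\tau'$ respectively, and restrict to the component of $u$ in $T-\Lambda$. The two resulting instances have the same lists at depths less than $k-1$. Apply Lemma 6 and note that $2.2/\rho<3$. ∎

We also need to bound the total influence of a sphere. In any instance, fix a vertex $u$ and a function $\varphi:[q]\to[0,1]$. For $v\ne u$ and $c\in L(v)$, write

$$\varphi_v(c)=\mathbb E[\varphi(\sigma_u)\mid\sigma_v=c],\qquad \operatorname{osc}\varphi_v=\max_{c\in L(v)}\varphi_v(c)-\min_{c\in L(v)}\varphi_v(c).$$

**Lemma 7.** For an instance on a tree and any $R\ge2$,
$$\sum_{v\in S_R(u)}\operatorname{osc}\varphi_v\le3\Delta^{3/2}\rho^R.$$

*Proof.* Let $v\in S_R(u)$ have parent $x$. Let $\tilde p$ be the marginal at $x$ after the edge $xv$ is deleted. Rooting the tree at $v$ shows that $\tilde p\in\mathcal P$. For $b\in L(x)$ and $c\in L(v)$,

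$$
\mu_x(b)\ge\tilde p(b)(1-p_v(b))\ge\frac{\tilde p(b)}2,\qquad
\mu(\sigma_x=b\mid\sigma_v=c)=\frac{\tilde p(b)\mathbf 1_{b\ne c}}{1-\tilde p(c)}\le2\tilde p(b).
$$

So the density $D_{v,c}(b)=\mu(\sigma_x=b\mid\sigma_v=c)/\mu_x(b)$ takes values in $[0,4]$. It has mean 1 under $\mu_x$. Since $x$ separates $u$ from $v$, the Markov property gives

$$\varphi_v(c)=\mathbb E[\varphi(\sigma_u)D_{v,c}(\sigma_x)].$$

Choose colors $c_v$ and $c'_v$ that maximize and minimize $\varphi_v$. For $x\in S_{R-1}(u)$, put

$$\psi_x=\sum_{v\text{ child of }x}(D_{v,c_v}-D_{v,c'_v}).$$

Then $|\psi_x|\le4\Delta$ and $\mathbb E\psi_x(\sigma_x)=0$. Hence

$$\sum_{v\in S_R(u)}\operatorname{osc}\varphi_v=\operatorname{Cov}\Big(\varphi(\sigma_u),\sum_x\psi_x(\sigma_x)\Big).$$

This covariance is the derivative at $t=0$ of the mean of $\varphi(\sigma_u)$ when $\mu$ is reweighted by $\exp(t\sum_x\psi_x(\sigma_x))$. The reweighting replaces each input $p_x$ at depth $R-1$ by the normalization of $p_xe^{t\psi_x}$. At $t=0$, the corresponding tangent vector has $\chi^2=\operatorname{Var}_{p_x}\psi_x\le16\Delta^2$.

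Since $0\le\varphi\le1$ and the entries of $\dot\Phi$ sum to zero, (6) bounds the covariance by $2.8\Delta^{3/2}\rho^{R-1}\le3\Delta^{3/2}\rho^R$. ∎

## 4. Graphs of large girth

From now on, let $R\ge2$ be the least integer for which

$$\delta:=5\Delta^{3/2}\rho^R\quad\text{satisfies}\quad\delta\,(1+R\log\Delta)\le\tfrac12.$$

Put

$$K=R+\lceil40\Delta R\log\Delta\rceil,\qquad g_0=2K+2.$$

Then $R=O(\Delta\log\Delta)$, $g_0=O(\Delta^2\log^2\Delta)$ and $\Delta^R\rho^K\le\rho^R$. Call an instance *good* if its girth is at least $g_0$. Pinning preserves goodness.

**Lemma 8.** In every good instance, for every vertex $u$ and every $\varphi:[q]\to[0,1]$,
$$\sum_{v\in S_R(u)}\operatorname{osc}\varphi_v\le\delta.$$

*Proof.* The ball of radius $K$ around $u$ induces a tree $T$, and $(T,L)$ is an instance. Let $\varphi_v^T$ denote the conditional expectations in that instance.

Fix $v\in S_R(u)$ and $c\in L(v)$. Condition $\mu$ on $\sigma_v=c$ and on all colors outside $T$. This gives an instance on $T-v$ whose lists differ from those of $(T,L)^{v=c}$ only at depth $K$. Apply Lemma 6 to the component of $u$, and average over the outside colors. We get

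$$|\varphi_v(c)-\varphi_v^T(c)|\le2.2\sqrt\Delta\,\rho^K.$$

Since $|S_R(u)|\le\Delta^R$, Lemma 7 bounds the required sum by

$$3\Delta^{3/2}\rho^R+4.4\sqrt\Delta\,\Delta^R\rho^K\le\delta.\qquad\blacksquare$$

Both applications below use induction on $|S_R(u)|$, together with three facts.

* Pinning $v\in S_R(u)$ replaces this sphere by $S_R(u)\setminus\{v\}$. Indeed, no shortest path from $u$ to another vertex at distance at most $R$ passes through $v$.
* If $S_R(u)$ is empty, the component of $u$ has at most $\Delta^R$ vertices.
* The harmonic numbers $H_j=\sum_{i=1}^j1/i$ satisfy $\delta H_j\le1/2$ for $0\le j\le\Delta^R$.

### Proof of Theorem 2

For a good instance $I$ and a vertex $u$, we define probability vectors $\hat\mu_k(I,u)$ on $L(u)$. Let $\hat\mu_0(I,u)$ be uniform.

For $k\ge1$, put $S=S_R(u)$. If $S$ is empty, let $\hat\mu_k(I,u)=\mu_u$, computed by enumerating the colorings of the component of $u$. Otherwise let

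$$
\hat\mu_k(I,u)=\frac1{|S|}\sum_{v\in S}\ \sum_{c\in L(v)}\hat\mu_{k-1}(I,v)(c)\;\hat\mu_k(I^{v=c},u). \tag{7}
$$

The recursion terminates because $(k,|S|)$ decreases lexicographically.

**Accuracy.** We claim that $d_{\rm TV}(\hat\mu_k(I,u),\mu_u)\le2^{-k}$ for all good $I$ and all $u$. This is trivial for $k=0$.

Assume the claim for $k-1$. We show by induction on $j=|S|$ that the error at level $k$ is at most $2^{1-k}\delta H_j$, which is at most $2^{-k}$. For $j=0$ the error is zero.

For $j\ge1$, integrate a function $\varphi:[q]\to[0,1]$ against (7). By the inner induction, replacing each integral against $\hat\mu_k(I^{v=c},u)$ by $\varphi_v(c)$ changes the result by at most $2^{1-k}\delta H_{j-1}$. Also $\sum_c\mu_v(c)\varphi_v(c)=\mathbb E\varphi(\sigma_u)$, so the outer induction gives

$$
\Big|\sum_c\hat\mu_{k-1}(I,v)(c)\,\varphi_v(c)-\mathbb E\varphi(\sigma_u)\Big|\le2^{1-k}\operatorname{osc}\varphi_v.
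$$

Average over $v\in S$ and apply Lemma 8. The total error is at most $2^{1-k}\delta(H_{j-1}+1/j)=2^{1-k}\delta H_j$. Taking the supremum over $\varphi$ proves the claim.

**Running time.** Unroll the recursion in $|S|$. This expresses each entry of $\hat\mu_k(I,u)$ by a sum–product formula of size at most a constant $M=M(q,\Delta)$. The inputs of the formula are entries of vectors $\hat\mu_{k-1}(\cdot,\cdot)$ and rationals of bounded size.

The fully expanded formula therefore has size $M^{O(k)}$. It can be constructed and evaluated exactly in time polynomial in $n$ and $M^k$.

**Counting.** Let $k=\lceil\log_2(4qn/\varepsilon)\rceil$. Choose any vertex $u$, and a color $c$ maximizing $\alpha=\hat\mu_k(I,u)(c)$. Since $\alpha\ge1/q$,

$$|\mu_u(c)/\alpha-1|\le\varepsilon/(4n).$$

Moreover, $Z(I)=Z(I^{u=c})/\mu_u(c)$. Pin $u$ to $c$ and repeat, with the same $k$, until no vertex remains. Output the product of the $n$ values $1/\alpha$.

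The ratio of this product to $Z(I)$ lies between $(1-\varepsilon/(4n))^n$ and $(1+\varepsilon/(4n))^n$, and hence in $[1-\varepsilon,1+\varepsilon]$. ∎

### Proof of Theorem 3

We use the following special case of [CLV, Theorem 1.12]. The connectivity hypothesis of that theorem holds for colorings with $q\ge\Delta+2$, as noted there.

> Let $q\ge\Delta+2$. Suppose that the uniform measure on the $q$-colorings of $G$, conditioned on any feasible partial coloring, has two properties. First, every nonzero single-vertex marginal probability is at least $b$. Second, the influence matrix has largest eigenvalue at most $\eta$. This matrix is indexed by feasible pairs (unpinned vertex, color). Its $((u,c),(v,c'))$ entry is $\mu(\sigma_v=c'\mid\sigma_u=c)-\mu_v(c')$ for $u\ne v$, and 0 for $u=v$. Then Glauber dynamics has $\varepsilon$-mixing time $O_{\Delta,b,\eta}(n\log(n/\varepsilon))$.

It suffices to verify both properties for all good instances.

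**Marginals.** Delete $u$ without changing any list. Whatever the other colors are, each former neighbor of $u$ now has at least two available colors. So all these neighbors avoid a given $c\in L(u)$ with probability at least $2^{-\Delta}$. The value $\mu_u(c)$ is proportional to this probability, with normalizing constant at most $q$. Thus we may take $b=2^{-\Delta}/q$.

**Influences.** Let $C$ be the supremum of $|\operatorname{Cov}(\varphi(\sigma_u),\psi)|$ over all good instances with at most $n$ vertices, all vertices $u$, all $\varphi:[q]\to[0,1]$, and all

$$\psi=\sum_v\psi_v(\sigma_v),\qquad\psi_v:[q]\to[0,1].$$

Clearly $C\le n$. We show by induction on $j=|S_R(u)|$ that each such covariance has absolute value at most $\Delta^R+\delta H_jC$.

For $j=0$, only the component of $u$ contributes, and the bound follows. For $j\ge1$ and $v\in S_R(u)$, the law of total covariance gives

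$$
\operatorname{Cov}(\varphi(\sigma_u),\psi)=\mathbb E\big[\operatorname{Cov}(\varphi(\sigma_u),\psi\mid\sigma_v)\big]+\operatorname{Cov}(\varphi_v(\sigma_v),\psi).
$$

In absolute value, the first term is at most $\Delta^R+\delta H_{j-1}C$ and the second is at most $C\operatorname{osc}\varphi_v$. Averaging over $v$ and applying Lemma 8 completes the induction. Hence $C\le\Delta^R+C/2$, so $C\le2\Delta^R$.

Now fix a row $(u,c)$ of the influence matrix. Let $\varphi$ be the indicator of $c$. Let $\psi_v$ be the indicator of the colors $c'$ for which the entry in column $(v,c')$ is positive. The sum of the absolute values in the row equals

$$2\operatorname{Cov}(\varphi(\sigma_u),\psi)/\mu_u(c)\le4\Delta^R/b.$$

So we may take $\eta=4\Delta^R/b$. ∎

## 5. The exact range of the Bandyopadhyay–Gamarnik formula

We now prove Theorem 4. For $q\ge\Delta+1$, statement (1) is the theorem of [BG].

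### 5.1 The case $q=\Delta$

Weak spatial mixing fails here, so we pass through positive temperature. For an arbitrary map $\sigma:V\to[q]$, let $\operatorname{mono}(\sigma)$ be its number of monochromatic edges. For $0\le w\le1$, put

$$P_G(w)=\sum_\sigma w^{\operatorname{mono}(\sigma)},\qquad B_G(w)=n\log q+m\log\Big(1-\frac{1-w}q\Big).$$

Thus $P_G(0)=Z(G)$. The *Potts measure* gives $\sigma$ probability proportional to $w^{\operatorname{mono}(\sigma)}$. We use the following case of [WXY, Theorem 1.1].

> Let $q=\Delta$ and fix $0<w\le1$. Consider the Potts measure on the complete $(\Delta-1)$-ary tree of height $h$, with the leaf colors fixed. Let $\gamma_h(w)$ be the maximum of $|\Pr(\text{root has color }c)-1/q|$ over all colors $c$ and all leaf colorings. Then $\gamma_h(w)\to0$ as $h\to\infty$.

**Lemma 9.** Let $q=\Delta$, $0<w\le1$ and $h\ge1$. If $G$ has girth at least $2h+2$, then
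$$|\log P_G(w)-B_G(w)|\le m\gamma_h(w)/w.$$

*Proof.* The bound $\gamma_h(w)$ also holds for every rooted tree of height at most $h$, with at most $\Delta-1$ children per vertex and with the colors at depth $h$ fixed. To see this, complete the tree by attaching subtrees whose leaves are not fixed. By color symmetry, the root marginal does not change. It is now an average of root marginals for fixed leaf colorings.

Let $uv$ be an edge of $G$. In $G-uv$, the ball of radius $h$ around $u$ is a tree of the kind just described, and it does not contain $v$. Condition on all colors at distance at least $h$ from $u$. This shows that, under the Potts measure on $G-uv$,

$$|\Pr(\sigma_u=\sigma_v)-1/q|\le\gamma_h(w).$$

Also,

$$P_G(w)/P_{G-uv}(w)=1-(1-w)\Pr(\sigma_u=\sigma_v).$$

This ratio and $1-(1-w)/q$ are both at least $w$. Their logarithms therefore differ by at most $\gamma_h(w)/w$. Delete the edges one at a time and sum the errors. ∎

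The next lemma lets us return to $w=0$. It is a counting form of Brooks' theorem, combining Lovász's precoloring idea [L] with the shifting of uncolored vertices used in [PS].

**Lemma 10.** Let $q=\Delta$ and let $G$ be connected and triangle-free. For $0<w\le1$,

$$Z(G)\le P_G(w)\le q^2w^{-2\Delta}(1+\sqrt{qw})^{2n}Z(G).$$

*Proof.* The first inequality is immediate.

**Choice of a root.** We choose an independent set $F$ and a vertex $r\notin F$ such that $G-F$ is connected. If some vertex has degree less than $\Delta$, take it as $r$ and let $F=\varnothing$.

Otherwise $G$ is $\Delta$-regular. Choose $r$ and a set $F$ of two of its neighbors so that the component $Q$ of $r$ in $G-F$ is as large as possible. The set $F$ is independent because $G$ is triangle-free.

Suppose $G-F$ has another component. That component contains a vertex $r'$ adjacent to some $x\in F$. Let $F'$ consist of two neighbors of $r'$ other than $x$. Then $F'$ avoids $Q\cup\{x\}$, so the component of $r'$ in $G-F'$ contains $Q\cup\{x,r'\}$. This contradicts maximality. Hence $G-F$ is connected.

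Fix a spanning tree of $G-F$ rooted at $r$. Order its vertices so that each comes before its parent.

**Completing a partial coloring.** For $U\subseteq V\setminus F$, let $\Omega_U$ be the set of proper colorings of $G-U$ that give color 1 to all of $F$. We claim that

$$
|\Omega_U|\le\binom n{|U|}Z(G). \tag{8}
$$

Start from an element of $\Omega_U$ and process the vertices of $G-F$ in order. If the current vertex $v$ is colored, do nothing. If it is uncolored, there are two cases.

1. Some color is absent from its neighbors. Give $v$ the least such color, and call $v$ a *stop*.
2. No color is absent. Then $v$ has $\Delta$ colored neighbors, all with different colors, so $v\ne r$. Give $v$ the color of its parent, and uncolor the parent.

The partial coloring stays proper, $F$ is untouched, and processed vertices stay colored. The output is therefore a proper coloring of $G$.

Case 2 preserves the number of uncolored vertices, and case 1 lowers it by one. So there are exactly $|U|$ stops. The set $U$ and the set of stops determine the uncolored set at every time, and hence the type of every step. A step of known type can be undone. Thus the output and the set of stops determine the input, which proves (8).

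**Summation.** Resetting the colors on $F$ to 1 is a map that is at most $q^2$-to-one. It creates at most $2\Delta$ monochromatic edges. Hence

$$P_G(w)\le q^2w^{-2\Delta}\sum_{\sigma:\ \sigma|_F\equiv1}w^{\operatorname{mono}(\sigma)}.$$

For each $\sigma$ in this sum, choose an endpoint outside $F$ from every monochromatic edge. The chosen set $U$ has $|U|\le\operatorname{mono}(\sigma)$, and $\sigma$ restricts to an element of $\Omega_U$. By (8), the sum is at most

$$
\sum_U(qw)^{|U|}|\Omega_U|\le Z(G)\sum_k\binom nk^2(qw)^k\le Z(G)(1+\sqrt{qw})^{2n}.\qquad\blacksquare
$$

We can now prove (1) for $q=\Delta$. Both $\log Z(G)$ and $B_G(0)$ are additive over components, and they are equal on trees. It therefore suffices to consider a connected graph of girth at least $g\ge4$ that contains a cycle. Such a graph has $n\ge g$.

We have $0\le B_G(w)-B_G(0)\le mw/(q-1)\le nw$. With $h=\lfloor g/2\rfloor-1$, Lemmas 9 and 10 give

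$$
\frac{|\log Z(G)-B_G(0)|}n\le\frac{\log(q^2w^{-2\Delta})}g+2\sqrt{qw}+\frac{\Delta\gamma_h(w)}{2w}+w.
$$

Let $g\to\infty$, and then let $w\to0$. This proves (1).

### 5.2 The case $2\le q<\Delta$

Let $\nu$ be a distribution on ordered pairs of distinct colors, with marginals $\nu_1$ and $\nu_2$. Write $\mathsf H$ for Shannon entropy, and put

$$\Psi(\nu)=\Delta\,\mathsf H(\nu)-(\Delta-1)\big(\mathsf H(\nu_1)+\mathsf H(\nu_2)\big).$$

At the uniform distribution this equals $\Psi_0=2\log q+\Delta\log(1-1/q)$. For $\Delta$-regular graphs, (1) would give $n^{-1}\log Z(G)\to\Psi_0/2$.

Let $f=\mathbf 1_{\{1\}}-\mathbf 1_{\{2\}}$, and take

$$\nu(c,c')=\frac{1+t(f(c)-f(c'))}{q(q-1)}\qquad(c\ne c').$$

Its marginals are $1/q\pm tf/(q-1)$. Taylor expansion gives

$$\Psi(\nu)=\Psi_0+\frac{2(\Delta-q)}{(q-1)^2}\,t^2+O(t^3).$$

Fix a small rational $t$ for which $\nu$ is positive and $\Psi(\nu)>\Psi_0$. Fix $g\ge4$, and let $N\to\infty$ through integers for which $N\nu$ is integral.

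Take disjoint sets $V_1,V_2$ of size $N$. Consider all pairs consisting of

* a coloring of $V_1\cup V_2$ with color frequencies $\nu_i$ on $V_i$, and
* a $\Delta$-tuple of perfect matchings between $V_1$ and $V_2$, each having exactly $N\nu(c,c')$ edges of color type $(c,c')$.

For a fixed coloring, each matching can be chosen in

$$\frac{\prod_c(N\nu_1(c))!\,\prod_{c'}(N\nu_2(c'))!}{\prod_{c\ne c'}(N\nu(c,c'))!}$$

ways. By Stirling's formula, the number of pairs is $(N!)^\Delta e^{N\Psi(\nu)+o(N)}$.

Choose a pair uniformly at random. Given the coloring, the matchings are independent. Each has a law invariant under color-preserving permutations of $V_2$, and every color class has size $\Theta(N)$. So, for fixed $j$, a matching contains $j$ specified edges with probability $O(N^{-j})$.

It follows that the expected number of cycles of length less than $g$ in the union of the matchings, including double edges, is at most a constant $C$ independent of $N$. At least half of the pairs therefore have at most $2C$ short cycles. There are only $(N!)^\Delta$ tuples of matchings. Hence some $\Delta$-regular bipartite multigraph on $2N$ vertices has at most $2C$ short cycles and at least $e^{N\Psi(\nu)-o(N)}$ proper colorings.

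It remains to remove the short cycles. Fix a $\Delta$-regular bipartite graph $J$ of girth at least $g$, and an edge $x'y'$ of $J$. Select at most $2C$ edges of the multigraph that meet all its short cycles. Replace each selected edge $xy$ by a fresh copy of $J-x'y'$ together with the edges $xy'$ and $x'y$.

The resulting graph $G$ is simple, bipartite and $\Delta$-regular. It has girth at least $g$ and $n=2N+O(1)$ vertices. Every proper coloring of the multigraph extends to $G$: in each copy of $J$, give the side containing $x'$ the color of $x$, and give the other side the color of $y$. Thus

$$n^{-1}\log Z(G)\ge\Psi(\nu)/2-o(1).$$

The gap $\Psi(\nu)-\Psi_0>0$ does not depend on $g$, so (1) fails. This completes the proof of Theorem 4. ∎
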